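\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[A counterexample to the Ahlfors--Grunsky conjecture]
{A counterexample to the Ahlfors--Grunsky conjecture on Bloch's constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Bloch's constant is strictly smaller than the value
$0.47186\ldots$ conjectured by Ahlfors and Grunsky in 1937. The
counterexample is obtained from their own Riemann surface by shearing
one row of triangles on one sheet. This enlarges the schlicht disks
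only to second order, but raises the conformal radius at a suitable
point to first order. The same construction shows that the locally
univalent Bloch constant is smaller than Rademacher's number
$0.54325\ldots$. More generally, no function with a cocompact group of
symmetries is extremal for Bloch's problem, although such functions
come arbitrarily close.
\end{abstract}

\thanks{The deformation used here is the infinitesimal form of the
``train track'' move for rhombic tilings; see Kenyon and Schlenker
\cite{KS}. The variational formula is that of Ahlfors and Bers
\cite{AB}. Triangles inscribed in schlicht disks were used for the
spherical Bloch problem by Bonk and Eremenko \cite{BE}.}

\maketitle

We begin by recalling how Bloch's constant is tied to the Schwarz
lemma, what has been believed about its value, and why. The belief
turns out to be mistaken (Theorem \ref{t1}), and no other periodic
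example can repair it (Theorem \ref{t2}).

The differential-geometric form of the Schwarz lemma dates from 1938.

\begin{lemma}[The Ahlfors Lemma \cite{A1}]
A holomorphic map from the hyperbolic plane to a Riemann surface with a
conformal metric of curvature $K\le -1$ does not increase the length of
any curve.
\end{lemma}

Osserman \cite{O} showed that this follows from shrinking lemmas for
finite geodesic disks. The simplest of them, which he derives from work
of Ros, implies that if $f$ maps the unit disk into a geodesic disk of
radius $R$ about $f(0)$, on a surface with $K\le0$, then
$\|df_0\|\le R$. There the derivative is bounded by the size of a disk
that {\em contains} the image, and the best constant is $1$. The
application that Ahlfors had in view was of the opposite kind: to bound
the derivative by the size of the disks {\em contained in} the Riemann
surface of $f$. (See \cite{Br} for the history.) For that problem the
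best constant has never been found.

{\bf Notation:} We use the upper half-plane $\HH$, with $z=x+iy$, as
our model of the disk. For a nonconstant holomorphic function $f$ on
$\HH$, put
\begin{equation}
\lambda_f(z)=2y\,|f'(z)|,\qquad \|f\|=\sup_{\HH}\lambda_f .
\end{equation}
In the unit disk, $\lambda_f$ becomes $(1-|z|^2)|f'(z)|$. A {\em
schlicht disk} of $f$ is an open euclidean disk onto which $f$ maps
some subdomain of $\HH$ bijectively. The supremum of the radii of the
schlicht disks is denoted by $b(f)$.

\begin{lemma}[Bloch's Theorem]
There is a constant $B>0$ such that
\begin{equation}\label{bloch}
b(f)\ge B\,\lambda_f(z)\quad\text{for all $f$ and all $z\in\HH$.}
\end{equation}
\end{lemma}

From now on $B$ is the largest such number, {\em Bloch's constant}.
Following Minda \cite{M}, we let $B_m$ be the largest constant for
which \eqref{bloch} holds when every zero of $f'$ has order at least
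$m$. Thus $B_1=B$, while $B_\infty$ is the constant for locally
univalent functions. If one counts all disks contained in the set
$f(\HH)$, schlicht or not, one gets {\em Landau's constant} $L$, and
$B\le B_m\le B_\infty\le L$.

Ahlfors deduced from his lemma that $B\ge\sqrt3/4=0.4330\ldots$ and
$L\ge 1/2$. The upper bounds come from the following functions.

\begin{example}\label{ex}
Let $m\in\{1,2,\dots,\infty\}$. Tile the plane by equilateral triangles
of circumradius $1$, and hence of height $3/2$, so that one of them,
$\Delta_0$, has its base on the real axis and its apex above it. Tile
$\HH$ by the reflections of an equilateral hyperbolic triangle $T_0$
with angles $\pi/(3m+3)$; for $m=\infty$ this is an ideal triangle. Map
$T_0$ conformally onto $\Delta_0$, vertices to vertices, and continue by
reflection. The result is a holomorphic function $f$ on $\HH$. Its
derivative has a zero of order $m$ at each vertex and no other zeros,
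and $b(f)=1$.

The function $\lambda_f$ is invariant under the symmetries of the
tiling. It therefore has the same value, which we call $1/A_m$, at the
centers of all the triangles, and its gradient vanishes there. In
particular $B_m\le A_m$.
\end{example}

For $m=1$ this is the example of Ahlfors and Grunsky \cite{AG}, who
computed
\begin{equation}
A_1=\sqrt{\frac{\sqrt3-1}{2}}\;
\frac{\Gamma(1/3)\,\Gamma(11/12)}{\Gamma(1/4)}=0.47186\ldots .
\end{equation}
For $m=\infty$ it is the universal covering of the complement of the
triangular lattice. Rademacher \cite{Ra} used it to show that
\begin{equation}
L\le A_\infty=\frac{\Gamma(1/3)\,\Gamma(5/6)}{\Gamma(1/6)}
=0.54325\ldots .
\end{equation}

\begin{conjecture}[Ahlfors and Grunsky, 1937]
$B=A_1$.
\end{conjecture}

\begin{remarks}
1. Rademacher conjectured that $L=A_\infty$, and the numbers $A_m$ have
been the natural candidates for all the constants $B_m$; see \cite{M}.

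2. The progress made so far has been on the lower bound. Heins \cite{H}
proved that $B>\sqrt3/4$, and explicit improvements began with Bonk
\cite{Bo} and with Chen and Gauthier \cite{CG}. As far as we know, the
upper bound has not been lowered since 1937.

3. There was good evidence for the conjecture. Baernstein and Vinson
\cite{BV} showed that the examples for $m=1$ and $m=\infty$ are local
minima with respect to small displacements of finitely many lattice
points. Bonk and Eremenko \cite{BE} solved the analogous problem for
meromorphic functions in the plane and spherical disks, and there a
symmetric example is indeed extremal.
\end{remarks}

Before giving the proof, let us describe the idea informally. Take one
horizontal row of triangles in the plane and shear it, sliding
everything above the row a little to the right. In each triangle of the
row the apex moves parallel to the base, that is, along the tangent to
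the circumscribed circle. The circumradii therefore do not change to
first order. If this is done on all sheets at once, nothing is gained.
The center of every triangle lies on a vertical axis of symmetry which
reverses the shear, so the conformal radius there is stationary too.

But the Riemann surface of $f$ has infinitely many sheets over the row,
and we are free to shear just one of them. Most of the centers are then
no longer protected by any symmetry. They all start with the same
conformal radius, so a first-order change at any one of them is enough.
We do not have to compute that change. The centers accumulate along the
boundary of $\HH$, and if the change vanished at all of them, analytic
continuation would show that no branch point had moved.

We need three lemmas. The first controls the schlicht disks.

\begin{lemma}[Triangle Lemma]\label{tri}
Let $g$ be holomorphic in $\HH$. Suppose that $\HH$ is covered by
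closed subsets, each of which is mapped by $g$ homeomorphically onto a
closed euclidean triangle of circumradius at most $R$, possibly with
its vertices removed. Suppose that every point of such a subset which
corresponds to a vertex is a zero of $g'$. Then $b(g)\le R$.
\end{lemma}

\begin{proof}
Every point $w$ of such a triangle is within distance $R$ of a vertex.
Indeed, put the circumcenter at $0$, let $R'\le R$ be the circumradius,
and write $w=\sum s_jw_j$ as a convex combination of the vertices. Then
$\sum s_j|w-w_j|^2=R'^2-|w|^2\le R^2$.

Suppose that $g$ maps a domain $U$ bijectively onto a disk of radius
greater than $R$, with center $g(z)$, $z\in U$. Let $T$ be one of the
given subsets containing $z$. The segment from $g(z)$ to the nearest
vertex of $g(T)$ lies in the disk, so it lifts to a path in $U$
starting at $z$. Apart from its endpoint it also lifts to $T$, and the
two lifts agree because $g$ is injective on the open set $U$. Since $T$
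is closed, the endpoint of the lift belongs to $T\cap U$. It
corresponds to a vertex and is therefore a zero of $g'$, which is
impossible in $U$.
\end{proof}

The second lemma is the standard quasiconformal variation. Given
$\nu\in L^\infty(\HH)$, extend it to the lower half-plane by
$\nu(\bar z)=\overline{\nu(z)}$, and put
\begin{equation}\label{v}
v(z)=-\frac1\pi\iint_{\CC}\nu(\zeta)\,
\frac{z(z-1)}{\zeta(\zeta-1)(\zeta-z)}\,dA(\zeta).
\end{equation}
This function is continuous in $\CC$ and real on the real axis, and
$\bar\partial v=\nu$ in the sense of distributions.

\begin{lemma}[Variation Lemma]\label{var}
Let $f$ be holomorphic and nonconstant in $\HH$. For small real $t$,
let $F_t:\HH\to\CC$ be locally Lipschitz, with
$\bar\partial F_t=\mu_t\,\partial F_t$ almost everywhere. Assume that
$$
F_t=f+t\psi+o(t)\ \text{ locally uniformly},\qquad
\mu_t=t\nu+o(t)\ \text{ in }L^\infty(\HH),
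$$
where $\psi$ is continuous. Then $F_t=f_t\circ\phi_t$, where $\phi_t$
is a quasiconformal homeomorphism of $\HH$ and $f_t$ is holomorphic.
The function
\begin{equation}\label{G}
G=\psi-f'v
\end{equation}
is holomorphic in $\HH$, and at each point $c$ where $f'(c)\ne0$,
\begin{equation}\label{first}
\lambda_{f_t}(c)=\lambda_f(c)
\left(1+t\,\re\frac{G'(c)}{f'(c)}+o(t)\right).
\end{equation}
\end{lemma}

\begin{proof}
Extend $\mu_t$ by reflection, and let $\phi_t$ be the quasiconformal
homeomorphism of the plane with this dilatation that fixes $0$, $1$ and
$\infty$. It preserves $\HH$, and $f_t=F_t\circ\phi_t^{-1}$ is
holomorphic. By the theorem of Ahlfors and Bers (\cite{AB};
\cite[Chapter V]{A2}), $\phi_t(z)=z+tv(z)+o(t)$ uniformly on compact
sets. Since $v$ is continuous, $\phi_t^{-1}(z)=z-tv(z)+o(t)$, and since
$\psi$ is continuous,
$$
f_t=f+t(\psi-f'v)+o(t)
$$
uniformly on compact subsets of $\HH$. So $G$ is holomorphic, and the
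expansion may be differentiated. This gives \eqref{first}.
\end{proof}

The third lemma replaces all computation. By a {\em half-plane} we mean
one side of a hyperbolic geodesic in $\HH$.

\begin{lemma}[Boundary Lemma]\label{bdry}
Let $f$ be holomorphic and nonconstant in $\HH$. Let $Z\subset\HH$ be a
set which accumulates at every point of the real axis, and at whose
points $\lambda_f$ is positive and has zero gradient. Let $\psi$ be
continuous, let $\nu\in L^\infty(\HH)$, and suppose that the function
$G$ given by \eqref{v} and \eqref{G} is holomorphic. Assume that $\psi$
and $\nu$ vanish in some half-plane, and that
\begin{equation}\label{stat}
\re\,(G'/f')=0\quad\text{on }Z.
\end{equation}
Then there is a polynomial $p$ such that
\begin{equation}\label{triv}
\psi=f'\,(v-p)\quad\text{throughout }\HH.
\end{equation}
\end{lemma}

\begin{proof}
The half-plane contains the upper half of a euclidean disk $D$ centered
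on the real axis. In $D$ the function $v$ is holomorphic, and it is
real on the diameter. In $D\cap\HH$ we have $G=-f'v$.

At a point of $Z$ the equation $\partial\log(y^2|f'|^2)=0$ reads
$f''/f'=i/y$. So at a point $x+iy$ of $Z\cap D$,
$$
\re\frac{G'}{f'}=\frac{\im v(x+iy)}{y}-\re v'(x+iy).
$$
By Taylor's formula at $x$, the two terms on the right are
$$
v'(x)-\frac{y^2}{6}v'''(x)+O(y^4)\quad\text{and}\quad
v'(x)-\frac{y^2}{2}v'''(x)+O(y^4),
$$
uniformly on compact subsets of $D$. Hence
\begin{equation}
\re\frac{G'}{f'}=\frac{y^2}{3}\,v'''(x)+O(y^4)\quad\text{on }Z\cap D.
\end{equation}
Divide by $y^2$ and let the point tend to any point of the diameter. By
\eqref{stat}, $v'''$ vanishes on the diameter, so $v$ coincides in $D$
with a polynomial $p$ of degree at most two. Then $G=-f'p$ in
$D\cap\HH$, and by the identity theorem in all of $\HH$. This is
\eqref{triv}.
\end{proof}

\begin{theorem}[Shearing Theorem]\label{t1}
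For every $m\in\{1,2,\dots,\infty\}$ we have $B_m<A_m$. In particular
$$
B<\sqrt{\frac{\sqrt3-1}{2}}\;
\frac{\Gamma(1/3)\,\Gamma(11/12)}{\Gamma(1/4)},
$$
and the Ahlfors--Grunsky conjecture is false.
\end{theorem}

\begin{proof}
Let $f$ be the function of Example \ref{ex}, and let $Z$ be the set of
centers of the triangles. It is invariant under a Fuchsian group of
finite covolume, so it accumulates at every point of the real axis.

We first select one sheet over one row. The strip $0\le\im w\le 3/2$ is
a chain of triangles $\Delta_j$, $j\in\mathbb Z$, each the reflection
of the preceding one in a common side. Let $T_j$ be the chain obtained
from $T_0$ by the corresponding reflections, so that $f$ maps $T_j$
onto $\Delta_j$ (without its vertices if $m=\infty$). Put
$$
\Sigma=\bigcup_j T_j .
$$
At most three triangles of the chain share a vertex. The angles of a
finite piece $T_j\cup\dots\cup T_k$ are therefore at most
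$\pi/(m+1)\le\pi/2$, and by induction on $k-j$ each such piece is a
convex polygon. Thus $\Sigma$ is closed and convex. Its boundary in
$\HH$ consists of those sides of the $T_j$ which are mapped to
horizontal segments, and on it $\im f$ takes only the values $0$ and
$3/2$.

Let $P:\HH\to\Sigma$ be the nearest point projection for the hyperbolic
metric, and define
\begin{equation}
\psi=\im f\circ P .
\end{equation}
This function is locally Lipschitz. It equals $\im f$ on $\Sigma$, and
off $\Sigma$ it is locally constant, with values $0$ and $3/2$. By
convexity, the geodesic containing a boundary side of $\Sigma$ bounds a
half-plane disjoint from $\Sigma$. Choosing one side of each kind, we
obtain two such half-planes $D_0$ and $D_1$, with
\begin{equation}\label{sides}
\psi=0\ \text{ on }D_0,\qquad \psi=3/2\ \text{ on }D_1 .
\end{equation}

Now put
\begin{equation}
F_t=f+t\psi .
\end{equation}
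On $\Sigma$ this is $f$ followed by the shear $w\mapsto w+t\im w$. On
every other triangle it is $f$ followed by a translation. Its
dilatation is zero off $\Sigma$, and on $\Sigma$ it is
$$
\mu_t=\frac{it}{2-it}\,\frac{\overline{f'}}{f'} .
$$
So Lemma \ref{var} applies, with $\nu=\frac i2\overline{f'}/f'$ on
$\Sigma$ and $\nu=0$ elsewhere. We obtain holomorphic functions $f_t$,
with $F_t=f_t\circ\phi_t$, and a holomorphic function $G$.

We next estimate $b(f_t)$. The map $F_t$ takes each triangle of the
tiling onto a euclidean triangle, preserving orientation, so it is
locally injective away from the vertices. If $m<\infty$, the image
angles at each vertex still add up to $2\pi(m+1)$, because three
sheared triangles with a common vertex still make up a straight angle.
Hence $f_t'$ has a zero of order $m$ at the $\phi_t$-image of each
vertex, and no other zeros. If $m=\infty$ it has no zeros.

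A sheared triangle has base $\sqrt3$ and height $3/2$, and its apex is
displaced by $3t/2$ from the perpendicular bisector of the base. Its
circumcenter is at distance $\frac12+\frac34t^2$ from the base, so the
square of its circumradius is
$$
\frac34+\left(\frac12+\frac34t^2\right)^2
=1+\frac34t^2+\frac9{16}t^4\le(1+t^2)^2 .
$$
All other triangles have circumradius $1$. By Lemma \ref{tri},
\begin{equation}\label{second}
b(f_t)\le1+t^2 .
\end{equation}

We claim that there is a center $c\in Z$ for which
\begin{equation}\label{u}
u=\re\frac{G'(c)}{f'(c)}\ne0 .
\end{equation}
If not, Lemma \ref{bdry} applies, since $\psi$ and $\nu$ vanish on
$D_0$. By \eqref{triv} and \eqref{sides} we then have
\begin{equation}\label{contra}
f'\,(v-p)=3/2\quad\text{on }D_1 .
\end{equation}
Choose a euclidean disk $D$, centered on the real axis, whose upper
half lies in $D_1$. Since $\nu=0$ on $D_1$, the function $v-p$ is
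holomorphic in $D$. At the points of $Z\cap D$ we have
$|f'|=1/(2A_my)$, and so $|v-p|=3A_my$ by \eqref{contra}. It follows
that $v-p$ vanishes on the diameter of $D$, and hence in all of $D$.
This contradicts \eqref{contra} and proves the claim.

Finally, the definition of $B_m$, together with \eqref{second} and
\eqref{first}, gives
$$
B_m\le\frac{b(f_t)}{\lambda_{f_t}(c)}
\le A_m\,\frac{1+t^2}{1+tu+o(t)} .
$$
By \eqref{u}, the right side is less than $A_m$ when $t$ is small and
has the same sign as $u$.
\end{proof}

\begin{corollary}
The equalities $B_\infty=L$ and $L=A_\infty$ cannot both hold.
\end{corollary}

\begin{remarks}
1. Theorem \ref{t1} does not conflict with the result of Baernstein and
Vinson. Our deformation moves infinitely many branch points, and it
treats different points over the same lattice point differently.

2. For the same reason it does not decide Rademacher's conjecture on
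$L$. In Landau's problem a point must be omitted by all sheets at once.

3. The proof gives no numerical value for $A_1-B$, and we make no claim
about the size of this difference.
\end{remarks}

One might hope to save the spirit of the conjecture by finding a better
periodic pattern of branch points. A general pattern has no rows to
shear. However, a count of parameters supplies a substitute, and we
have

\begin{theorem}[More General Shearing Theorem]\label{t2}
Let $m<\infty$. Let $f$ be a nonconstant holomorphic function on $\HH$
such that every zero of $f'$ has order at least $m$. If $\lambda_f$ is
invariant under a Fuchsian group $\Gamma$ with compact quotient, then
\begin{equation}
b(f)>B_m\,\|f\| .
\end{equation}
In particular, no such function is extremal for Bloch's constant.
\end{theorem}

\begin{proof}
Suppose instead that $b(f)=B_m\|f\|$. Let $Z$ be the set where
$\lambda_f$ attains its maximum. It is nonempty and $\Gamma$-invariant,
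so it satisfies the hypotheses of Lemma \ref{bdry}.

Passing to a subgroup of finite index, we may assume that
$X=\HH/\Gamma$ is a closed surface, of genus $g\ge2$. The metric
$|f'|\,|dz|$ descends to a flat metric on $X$ with cone points at the
zeros of $f'$. Such points exist by the Gauss--Bonnet formula. A
closed flat surface with cone points has a Delaunay triangulation
\cite{BS}: a triangulation by euclidean triangles, with the cone points
as vertices, in which each triangle is inscribed in an isometrically
immersed open disk containing no cone point. We lift this triangulation
to $\HH$. Then $f$ maps each triangle homeomorphically onto a plane
triangle, whose circumscribed disk is a schlicht disk of $f$. So all
circumradii are at most $b(f)$.

Let $\ell_e$ be the flat length of the edge $e$. By a {\em flex} we
mean a bounded real function $\sigma$ on the edges such that replacing
$\ell$ by $\ell+t\sigma$ changes to first order neither the
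circumradius of any triangle nor the angle sum at any vertex. These are
linear conditions, one for each triangle and one for each vertex.

\medskip\noindent
{\em Step 1: periodic flexes satisfy \eqref{stat}.} Let $\sigma$ be a
flex invariant under a subgroup $\Gamma'$ of finite index in $\Gamma$.
On the closed surface $\HH/\Gamma'$, consider the map that assigns to
the edge lengths the angle sums $\Theta_a$ at the vertices $a$. It
takes values in a hyperplane, since $\sum\Theta_a$ is $\pi$ times the
number of triangles.

This map is a submersion into the hyperplane. To see this, choose a
number $s_a$ for each vertex and multiply the length of each edge $ab$
by $e^{t(s_a+s_b)/2}$. By the law of cosines, the angles
$\theta_a,\theta_b,\theta_c$ of a triangle $abc$ vary according to
$$
\dot\theta_a=\tfrac12(s_b-s_a)\cot\theta_c
+\tfrac12(s_c-s_a)\cot\theta_b
$$
(compare \cite{L}). Hence $-\sum s_a\dot\Theta_a$ is the Dirichlet
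integral of the piecewise linear function with values $s_a$. The linear
map $s\mapsto\dot\Theta$ therefore has only the constants in its
kernel, and its image is the whole tangent space of the hyperplane.

By the implicit function theorem there is a smooth family of
$\Gamma'$-invariant edge lengths $\ell+t\sigma+O(t^2)$ for which all
angle sums are exactly constant. Fix a triangle $T_*$, a side of it,
and an endpoint of that side. Lay out the triangles with their new side
lengths in the plane, starting with $T_*$, and keeping the position of
that endpoint and the direction of that side as they are under $f$. The
angle sums are multiples of $2\pi$ and $\HH$ is simply connected, so
the position of each triangle is well defined. Let $F_t$ be, on each
triangle, $f$ followed by the affine map onto the new triangle.

The family $F_t$ satisfies the hypotheses of Lemma \ref{var}. The
estimate for $\mu_t$ is uniform because there are only finitely many
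triangles modulo $\Gamma'$. We note two facts about the resulting
$\psi$ and $\nu$. On any triangle, $\psi$ depends only on the values of
$\sigma$ along a chain of adjacent triangles leading to it from $T_*$.
The function $\nu$ depends only on the values of $\sigma$ on the sides
of the triangle itself, and $|\nu|\le C\sup|\sigma|$, with $C$
independent of $\Gamma'$.

The zeros of $f_t'$ have the same orders as those of $f'$, and
$b(f_t)\le b(f)+O(t^2)$ by Lemma \ref{tri}. So for $c\in Z$,
$$
\lambda_{f_t}(c)\le b(f_t)/B_m\le\lambda_f(c)+O(t^2) .
$$
Since $t$ may have either sign, \eqref{first} shows that \eqref{stat}
holds.

\medskip\noindent
{\em Step 2: a periodic flex that vanishes along a closed geodesic.}
Choose a nonseparating simple closed hyperbolic geodesic in $X$. Cut
$X$ along it and glue $N$ copies cyclically, to obtain a covering
surface $X_N=\HH/\Gamma_N$. Let $\gamma\subset X_N$ be one lift of the
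geodesic. The number of triangles of $X_N$ that meet $\gamma$ is
bounded independently of $N$.

We look for a $\Gamma_N$-invariant flex which vanishes on the sides of
all these triangles. There is one unknown for each edge of $X_N$. There
is one equation for each triangle, one for each vertex, and a bounded
number of further equations. By Euler's formula, the number of edges
exceeds the number of triangles and vertices together by $N(2g-2)$. So
for large $N$ there is such a flex $\sigma\ne0$. Fix $N$ and $\sigma$.

\medskip\noindent
{\em Step 3: passage to a single sheet.} The preimage of $\gamma$ is a
family of disjoint geodesics, which cut $\HH$ into convex regions. If
$\mathcal S$ is any set of these regions, let $\sigma^{\mathcal S}$
equal $\sigma$ on the edges contained in a region of $\mathcal S$, and
zero on all other edges. This is again a flex. Indeed, a triangle with
a side on which $\sigma\ne0$ lies inside one region, and all such
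triangles at a given vertex lie inside the same region.

Choose a region $Y$ containing an edge on which $\sigma\ne0$. Its
stabilizer $H$ in $\Gamma_N$ is the fundamental group of a component of
$X_N\setminus\gamma$, so it is finitely generated. By Scott's theorem
\cite{S}, every finitely generated subgroup of a surface group is an
intersection of subgroups of finite index. Thus $H=\bigcap_k H_k$ for a
decreasing sequence of subgroups $H_k$ of finite index in $\Gamma_N$.
Let $\mathcal S_k$ be the $H_k$-orbit of $Y$. Each region other than
$Y$ belongs to only finitely many $\mathcal S_k$. The periodic flexes
$\sigma^{\mathcal S_k}$ are therefore uniformly bounded, and on each
edge they are eventually equal to $\sigma^{\{Y\}}$.

Let $D_0$ be a half-plane disjoint from $Y$ and bounded by one of the
geodesics that bound $Y$. Choose the base triangle $T_*$ so that it
meets $D_0$, and let $\psi_k,\nu_k,v_k,G_k$ be the functions given by
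Step 1 for $\sigma^{\mathcal S_k}$. On each triangle $\psi_k$ and
$\nu_k$ are eventually independent of $k$; call their limits $\psi$ and
$\nu$. The $\nu_k$ are uniformly bounded. By dominated convergence in
\eqref{v}, $v_k\to v$ pointwise and locally boundedly. Hence $G_k$
converges locally uniformly to the holomorphic function $G=\psi-f'v$,
and $G$ satisfies \eqref{stat}.

The flex $\sigma^{\{Y\}}$ vanishes on the sides of every triangle that
meets $D_0$, and any such triangle is joined to $T_*$ by a chain of
triangles that meet $D_0$. So $\psi=0$ and $\nu=0$ on $D_0$. Lemma
\ref{bdry} now gives $\psi=f'(v-p)$. In particular $\psi$ vanishes at
every zero of $f'$, that is, at every vertex. But for an edge $e$ with
endpoints $a$ and $b$,
$$
\ell_e\,\sigma^{\{Y\}}_e
=\re\left[\bigl(\psi(a)-\psi(b)\bigr)\overline{\bigl(f(a)-f(b)\bigr)}
\right].
$$
Thus $\sigma^{\{Y\}}=0$, contrary to the choice of $Y$. This completes
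the proof.
\end{proof}

\begin{remark}
The inequality in Theorem \ref{t2} is not uniform. In fact $B$ is the
infimum of $b(f)/\|f\|$ over the functions allowed there for $m=1$.

To see this, let $\delta>0$, and take $h$ holomorphic in the unit disk
with $h'(0)=1$ and $b(h)<B+\delta$. Choose a Jordan domain $\Omega$,
relatively compact in the disk and containing $\{|z|\le1-\delta\}$,
whose boundary avoids the zeros of $h'$ and is mapped by $h$ to a path
made of horizontal and vertical segments. Mark the corners of
$\partial\Omega$, and enough other boundary points, at least four in
all, so that consecutive marks are at most $\delta$ apart in the metric
$|h'|\,|dz|$. Double $\Omega$ across its boundary, and pass to the
simply connected covering of the double that is branched to order four
over the marks.

This covering is $\HH$, and its covering group is cocompact. The lifted
flat metric has cone angles that are multiples of $2\pi$, and at least
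$4\pi$ over the marks. It is therefore $|f'|\,|dz|$ for a holomorphic
function $f$, and $\lambda_f$ is invariant under the group. Since
$\Omega$ lifts to $\HH$, the Schwarz lemma gives $\|f\|\ge1-\delta$.
Every point over $\partial\Omega$ is within flat distance $\delta$ of a
zero of $f'$. So if the radius of a schlicht disk of $f$ is reduced by
$\delta$, the smaller disk lies in one copy of $\Omega$ or of its
mirror image. Hence $b(f)\le B+2\delta$.
\end{remark}

Thus periodic surfaces, of which the Ahlfors--Grunsky surface is the
simplest, approach Bloch's constant as closely as one likes, and none
of them attains it.

\end{document}
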